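\documentclass{amsart}
\usepackage{amssymb}
\newcommand\F{\mathbb{F}}
\newcommand\cP{\mathcal{P}}
\newcommand\cT{\mathcal{T}}
\newcommand\cH{\mathcal{H}}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{ex}[thm]{Example}

\begin{document}

\title{A fourth-root lower bound on MOLS and HMOLS}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $N(h^n)$ be the largest number of mutually orthogonal latin squares sharing a partition into $n$ holes of size $h$. Bailey, del Valle and Dukes proved that $N(h^n)\ge(\log n)^{1/2-o(1)}$ for fixed $h$, and asked for a bound that is a power of $n$. We prove that $N(h^n)\ge n^{1/4}/(\log n)^C$ for all $n>n_0(h)$, where $C$ is an absolute constant. The case $h=1$ gives $n^{1/4-o(1)}$ mutually orthogonal latin squares of every order $n$, improving the exponents $1/14.8$ of Beth and $1/14.3$ of Lu. The proof starts from two direct constructions over $\F_p^2$. These pass through two product constructions, whose parameters are found using bounded gaps between primes and the circle method.
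\end{abstract}

\maketitle

\section{Introduction}

\subsection{Overview}

A \emph{latin square} of order $n$ is an $n\times n$ array on $n$ symbols in which no row or column repeats a symbol. Two such squares are \emph{orthogonal} if their superposition shows every ordered pair of symbols. We write $N(n)$ for the largest number of mutually orthogonal latin squares (MOLS) of order $n$. For prime powers, $N(n)=n-1$. For arbitrary large $n$, a lower bound of the form $n^c$ was first obtained by Chowla, Erd\H{o}s and Straus \cite{CES}. Wilson \cite{Wilson} reached the exponent $1/17$, Beth \cite{Beth} reached $1/14.8$, and Lu \cite{Lu} reached $10/143=1/14.3$. We know of no later improvement to the exponent, although bounds for individual orders continue to improve; see \cite{Rosin}.

Now let the rows, columns and symbols be indexed by a set $V$ that is partitioned into $n$ \emph{holes} $H_1,\dots,H_n$ of size $h$. In a \emph{holey latin square of type $h^n$}, the cells of each $H_i\times H_i$ are empty, and each row or column indexed by an element of $H_i$ lists the symbols of $V\setminus H_i$. Two such squares are orthogonal if their superposition shows every ordered pair of symbols from different holes. The largest number of mutually orthogonal holey squares (HMOLS) of this type is denoted $N(h^n)$. The analogous number for squares of order $n$ with a single hole of size $h$ is denoted $N(n;h)$. Filling the diagonal shows that $N(n)\ge N(1^n)$.

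Small sets of HMOLS are constructed in \cite{ABG,DS}, among other places. The general bound we improve is that of Bailey, del Valle and Dukes \cite{BDD}. They showed that, for fixed $h\ge2$ and large $k$, there are $k$ HMOLS of type $h^n$ once $n\ge k^{(3+\epsilon)\omega(h)k^2}$, where $\omega(h)$ counts the primes dividing $h$. This gives $N(h^n)\ge(\log n)^{1/2-o(1)}$. They also proved $N(n;h)>n^{1/29.6}$ for large $n$. They posed the problems of raising this last exponent and of bounding $N(h^n)$ below by some power of $n$. Our main result is the following.

\begin{thm}\label{main}
There are absolute constants $C$ and $v_0$ with the following property. If $h,n$ are positive integers with $v=hn\ge v_0$ and $h\le v^{1/4}/(\log v)^C$, then
\[
N(h^n)\ge \frac{v^{1/4}}{(\log v)^C}.
\]
\end{thm}

Thus, for fixed $h$, the threshold for $k$ HMOLS falls from $k^{O(k^2)}$ to $k^{4+o(1)}$. The theorem and its proof settle both problems from \cite{BDD} and improve the bound for ordinary MOLS.

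\begin{cor}\label{consequences}
\textup{(a)} For fixed $h\ge1$ and all sufficiently large $n$, each of $N(n)$, $N(h^n)$ and $N(n;h)$ is at least $n^{1/4}/(\log n)^C$.

\textup{(b)} For $\delta>0$ and $n>n_0(\delta)$, we have $N(h^n)\ge n^{1/12-\delta}$ for every $h\ge1$.
\end{cor}

\subsection{Related objects}

We use transversal designs with a prescribed set of uncovered pairs. Throughout, $k\ge3$ is the block size. Let $V$ be a set of symbols and let $\Lambda\subseteq V^2$ be a symmetric relation. A \emph{design on $V$ with leave $\Lambda$} is a list of \emph{blocks} $(x_1,\dots,x_k)\in V^k$ such that, for all $i\ne j$, the pairs $(x_i,x_j)$ run through $V^2\setminus\Lambda$, each occurring once. These pairs are said to be \emph{covered}. To \emph{cover a graph} is to cover exactly its ordered pairs of adjacent vertices. Designs covering disjoint sets of pairs can be combined by taking all of their blocks.

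We regard $\Lambda$ as a graph with loops, and ignore symbols in no pair of $\Lambda$ when speaking of its components. A component of the form $H^2$ is a \emph{hole}. A design whose leave consists of $n$ holes of size $h$ partitioning $V$ is a holey transversal design HTD$(k,h^n)$. It is equivalent to $k-2$ HMOLS of type $h^n$, with the first two coordinates of a block giving the row and column. Likewise, an empty leave corresponds to MOLS and a single hole corresponds to $N(n;h)$; see \cite{BDD,Handbook}.

Three classical designs are used without further comment. A constant block $(x,\dots,x)$ covers only $(x,x)$. If $q\ge k$ is prime and $\xi_1,\dots,\xi_k\in\F_q$ are distinct, then the blocks $(a+b\xi_i)_{i\le k}$ with $a\in\F_q$ and $b\in\F_q^\times$ cover $K_q$; adding the constant blocks makes the leave empty. Finally, the direct product of a design on $h$ symbols with empty leave and an HTD$(k,1^n)$ is an HTD$(k,h^n)$. In particular, an HTD$(k,w^{w'})$ exists for all primes $w,w'\ge k$.

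\subsection{Graph decompositions}

We need two results on graphs. The first is a weak form of a theorem of Barber, K\"uhn, Lo and Osthus.

\begin{thm}[\cite{BKLO}]\label{dense}
Let $F$ be a graph whose degrees have greatest common divisor $1$. There is $\delta>0$ such that, for all large $w$, every graph $G$ on $w$ vertices with minimum degree at least $(1-\delta)w$ and with $e(F)\mid e(G)$ has an edge-decomposition into copies of $F$.
\end{thm}

\begin{thm}[Hajnal and Szemer\'edi \cite{HS}]\label{equitable}
A graph of maximum degree less than $s$ has a proper $s$-colouring whose classes differ in size by at most one.
\end{thm}

\subsection{Outline}

The earlier bounds on $N(n)$ use a sieve to find consecutive orders that both carry many MOLS. We avoid this step. Section~\ref{sec:direct} shows how to adjoin a multiple of $p$, or of $p-1$, new symbols to $\F_p^2$, where the prime $p$ need be only slightly larger than $k$. In Section~\ref{sec:recursive}, these designs are assembled into designs on about $k^3$ symbols in which many small holes can be prescribed. In Section~\ref{sec:bounds}, we find ten suitably spaced orders of this kind and combine them to reach any order of size about $k^4$. Section~\ref{sec:future} lists what remains open.

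\section{Two direct constructions}\label{sec:direct}

Both constructions are in the spirit of quasi-difference matrices \cite{Handbook}, in that each base block accounts for a whole class of pairs. For classes that are cosets of a subspace, this idea appears in \cite{AC}; for cyclotomic classes, it appears in \cite{BDD,DS}. Here we arrange that the class covered in coordinates $i,j$ is a \emph{sum} of a term depending on $i$ and a term depending on $j$. The following observation then makes room for new symbols.

Given integers $r\ge0$ and $\lambda\ge rk$, put
\[
I=\{0,1,\dots,\lambda+2r-1\},\qquad Z_i=\{(i-1)r,\dots,ir-1\}\quad(1\le i\le k).
\]
For $b\in I$, let $z_i(b)$ be the number of elements of $Z_i$ less than $b$.

\begin{lemma}\label{rank}
For $i\ne j$, the map $b\mapsto b-z_i(b)-z_j(b)$ is a bijection from $I\setminus(Z_i\cup Z_j)$ to $\{0,1,\dots,\lambda-1\}$.
\end{lemma}

\begin{proof}
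The domain has $\lambda$ elements, and the image of $b$ is the number of them that are less than $b$.
\end{proof}

\subsection{Quadratic polynomials}

\begin{prop}\label{affine}
Let $p\ge k$ be prime and let $0\le r\le p/k$. If $|E|=rp$, there is a design on $\F_p^2\sqcup E$ with leave $E^2$.
\end{prop}

\begin{proof}
Take $\lambda=p$, $E=\F_p\times\{\infty_1,\dots,\infty_r\}$, and distinct $\xi_1,\dots,\xi_k\in\F_p$. For each $b\in I$ and each polynomial $f$ over $\F_p$ of degree at most two, form the block whose $i$th entry is
\[
\begin{cases}
\bigl(f(\xi_i),\ f'(\xi_i)+b/2-z_i(b)\bigr)&\text{if }b\notin Z_i,\\
\bigl(f(\xi_i),\ \infty_l\bigr)&\text{if $b$ is the $l$th element of }Z_i.
\end{cases}
\]
The $Z_i$ are disjoint, so no block has two entries in $E$.

Fix $i\ne j$. The values $f(\xi_i),f(\xi_j),f'(\xi_j)$ can be prescribed arbitrarily and determine $f$. Also,
\begin{equation}\label{trapezoid}
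f'(\xi_i)+f'(\xi_j)=2\,\frac{f(\xi_i)-f(\xi_j)}{\xi_i-\xi_j}.
\end{equation}
An $i$th entry in $E$ and a $j$th entry in $\F_p^2$ determine first $b$ and then $f$, so they occur in exactly one block. If the entries are $(x,y),(x',y')\in\F_p^2$, then \eqref{trapezoid} forces
\[
b-z_i(b)-z_j(b)=y+y'-2\,\frac{x-x'}{\xi_i-\xi_j}\quad\text{in }\F_p.
\]
By Lemma~\ref{rank}, exactly one $b\notin Z_i\cup Z_j$ satisfies this. Then $x,x',y'$ determine $f$, and \eqref{trapezoid} shows that the resulting block has the required value of $y$.
\end{proof}

\begin{ex}\label{pp1}
Take $k=p$ and $r=1$, and fill the hole of size $p$. This gives $N(p(p+1))\ge p-2$ for every odd prime $p$. For instance, $N(132)\ge9$ and $N(182)\ge11$.
\end{ex}

\subsection{Chords of a hyperbola}

The second construction adjoins symbols in batches of $p-1$. It can also cover a few pairs of new symbols, which is what eventually produces small holes.

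\begin{prop}\label{linear}
Let $p$ and $p+g$ be odd primes with $g>0$. Let $e,r\ge0$ be integers with $eg\le r$ and $(r+1)k\le(p-1)/2$. Let $|E|=r(p-1)+eg$, and let $G$ consist of $ep$ vertex-disjoint copies of $K_g$ in $E$. Then there is a design on $\F_p^2\sqcup E$ that covers all pairs outside $E^2$, and within $E^2$ covers exactly $G$.
\end{prop}

\begin{proof}
Take $\lambda=(p-1)/2$, and let $\theta$ generate the group of nonzero squares in $\F_p$. For $b\in I$ and $1\le i\le k$, put
\[
a_i(b)=i-z_i(b),\qquad x_{b,i}=\bigl(\theta^{-a_i(b)},\ \theta^{\,b+a_i(b)}\bigr)\in\F_p^2.
\]
Since $z_i(b)$ is non-increasing in $i$, we have $1-r\le a_1(b)<\dots<a_k(b)\le k$. These exponents are therefore distinct modulo $\lambda$. For $i\ne j$, the line joining $x_{b,i}$ and $x_{b,j}$ has slope
\[
-\theta^{\,b+a_i(b)+a_j(b)}=-\theta^{\,i+j}\,\theta^{\,b-z_i(b)-z_j(b)}.
\]
Call a direction \emph{used} if its slope is the negative of a nonzero square, and \emph{spare} otherwise. By Lemma~\ref{rank}, as $b$ runs over $I\setminus(Z_i\cup Z_j)$, the vector $x_{b,i}-x_{b,j}$ takes each used direction once.

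Choose $e$ of the $(p+3)/2$ spare directions, and write $E=E_1\sqcup\dots\sqcup E_r$ as follows. For each chosen direction, $g$ of the $E_l$ are copies of the set of $p$ lines in that direction. The other $E_l$ are copies of $\F_p^\times$. Label $E$ so that the $g$ copies of each line form one clique of $G$.

For each $(b,s,c)\in I\times\F_p^\times\times\F_p^2$ we form a block. Its $i$th entry is $sx_{b,i}+c$ if $b\notin Z_i$. If $b$ is the $l$th element of $Z_i$, the entry lies in $E_l$: it is $s$ if $E_l$ is a copy of $\F_p^\times$, and otherwise it is the line of $E_l$ through $sx_{b,i}+c$. No block has two entries in $E$.

Fix $i\ne j$ and a $j$th entry $y\in\F_p^2$, so that $c=y-sx_{b,j}$. There are three kinds of $i$th entry.
\begin{itemize}
\item A point $x\in\F_p^2$ requires $s(x_{b,i}-x_{b,j})=x-y$. There is one such block if $x-y$ is nonzero and has a used direction, and none otherwise.
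\item An element of a copy of $\F_p^\times$ determines $b$ and $s$, so there is one such block.
\item A line $\ell\in E_l$ determines $b$, and requires $y+s(x_{b,i}-x_{b,j})\in\ell$. As $\ell$ has a spare direction, there is a unique solution $s\in\F_p$. It is nonzero exactly when $y\notin\ell$.
\end{itemize}
To finish, for every line $\ell$ in a spare direction, cover the complete graph on the points of $\ell$ together with the copies of $\ell$ in $E$. This is possible because its order is $p$ or $p+g$. Then add the constant blocks for $x\in\F_p^2$. These blocks cover the missing pairs outside $E^2$, together with $G$.
\end{proof}

\section{Recursive constructions}\label{sec:recursive}

\subsection{A weighting construction}

The next result is a version of Wilson's construction \cite{Wilson}, as extended by Wojtas \cite{Wojtas} and by Brouwer and van Rees \cite{BvR}. We choose coordinates that keep track of the leaves.

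Let $t\ge k$ be prime and let $\sigma_1,\dots,\sigma_k\in\F_t$ be distinct. Let $M=\bigsqcup_{a\in\F_t}M_a$, with empty parts allowed. Let $U$ be a further set, each element $u$ of which is assigned a line $\ell(u)$ of $\F_t^2$ whose slope is none of the $\sigma_i$. For $z=(a,b)\in\F_t^2$, put
\[
U_z=\{u\in U:z\in\ell(u)\},\qquad V_z=(M_a\times\{b\})\sqcup U_z.
\]
We identify $V_z$ with the subset $M_a\sqcup U_z$ of $M\sqcup U_z$.

\begin{prop}\label{weight}
Suppose that for each $z$ there is a design $D_z$ on $M\sqcup U_z$ with leave $\Lambda_z\subseteq V_z^2$, and that no pair in $U^2$ is covered by two of these designs. Then there is a design on $(M\times\F_t)\sqcup U$ in which a pair in $U^2$ is covered if and only if some $D_z$ covers it, and any other pair is covered if and only if it lies in no $\Lambda_z$.
\end{prop}

\begin{proof}
For $z=(a,b)$, let $\phi_{z,i}$ fix $U_z$ and send $x\in M_{a'}$ to $(x,\,b+\sigma_i(a'-a))$. This map is injective, and on $M_a\sqcup U_z$ it is the identification above, whatever the value of $i$. Apply $\phi_{z,i}$ to the $i$th entries of the blocks of $D_z$, and take the resulting blocks for all $z$. The claim about $U^2$ is immediate.

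A symbol $(x,c)$ with $x\in M_{a'}$ is in the image of $\phi_{z,i}$ exactly when $z$ is on the line of slope $\sigma_i$ through $(a',c)$. A symbol $u\in U$ is in the image exactly when $z\in\ell(u)$. So an $i$th and a $j$th entry, not both in $U$, determine two non-parallel lines, and hence a unique $z$. The pair is covered once unless its preimage is in the leave of $D_z$, that is, unless the pair lies in $\Lambda_z$. By uniqueness of $z$, it lies in no other $\Lambda_{z'}$.
\end{proof}

\subsection{Designs with many small holes}

Fix integers $2\le g<g'$ with $\gcd(g-1,g'-1)=1$, and put
\[
\alpha_1=g'\binom g2,\qquad \alpha_2=g\binom{g'}2,\qquad \alpha=\alpha_1+\alpha_2.
\]
In this subsection, $p$ tends to infinity through primes for which $p+g$ and $p+g'$ are prime. The block size $k$ and primes $t,w,w'$ vary with $p$, subject to
\begin{equation}\label{regime}
w\sim w'\sim\sqrt{\alpha pt},\qquad w\ge p\log^2p,\qquad kw=o(p^2).
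\end{equation}
In particular, $k=o(p)$, $p=o(w)$ and $w=o(t)$. The results are asserted for all sufficiently large $p$.

A \emph{layer} is a graph consisting either of $g'p$ vertex-disjoint copies of $K_g$ or of $gp$ vertex-disjoint copies of $K_{g'}$. The two kinds have $p\alpha_1$ and $p\alpha_2$ edges. Proposition~\ref{linear} can cover either kind inside the same set of $r(p-1)+gg'$ new symbols.

\begin{lemma}\label{layers}
Let $G$ be a graph on $w$ vertices with minimum degree at least $w-4p$, in which at least $w/2$ vertices are adjacent to all others. Then $G$ has an edge-decomposition into exactly $t$ layers and some cliques of prime order at least $p$.
\end{lemma}

\begin{proof}
We first adjust the number of edges. Put $c=\alpha_2-\alpha_1>0$. There are $\gg p/\log p$ primes $q\in[p,2p)$ with $q\equiv-1\pmod{2c}$. For these, $\binom q2\equiv1\pmod c$, and $\binom q2$ takes each value modulo $p$ at most twice. By the Cauchy--Davenport theorem, there is $s_0=O(\log p)$ such that, for each $s\ge s_0$, sums of $s$ such numbers $\binom q2$ represent every residue modulo $p$. Choosing $s$ suitably modulo $c$, we can represent any residue modulo $pc$ with $O(\log p)$ summands. Since $p\log p=o(w)$, the corresponding cliques fit disjointly among the vertices of full degree. We may therefore remove cliques of prime order to leave a graph $G'$ of minimum degree $(1-o(1))w$ with
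\[
e(G')\equiv pt\alpha_1\pmod{pc}.
\]
Thus $e(G')=p(t_1\alpha_1+t_2\alpha_2)$ for integers $t_1,t_2$ with sum $t$. As $e(G')\sim w^2/2\sim pt\alpha/2$, we have $t_1\sim t_2\sim t/2$.

Suppose $t_1\ge t_2$; the other case is symmetric. Greedily remove $g'p(t_1-t_2)=o(w^2)$ edge-disjoint copies of $K_g$. At each step avoid the vertices that have already lost $\gamma w$ edges in this process, where $\gamma\to0$ slowly enough that there are only $o(w)$ of them. The minimum degree stays $(1-o(1))w$, so the next copy always exists. There remain $pt_2\alpha$ edges. By Theorem~\ref{dense}, they decompose into $pt_2$ copies of the disjoint union of $g'$ copies of $K_g$ and $g$ copies of $K_{g'}$.

We have now decomposed $G'$ into $g'pt_1$ copies of $K_g$ and $gpt_2$ copies of $K_{g'}$. Each copy of $K_g$ shares a vertex with at most $gw/(g-1)\le2w<t_1$ others. Theorem~\ref{equitable}, applied to their intersection graph, sorts them into $t_1$ layers. In the same way, the copies of $K_{g'}$ form $t_2$ layers.
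\end{proof}

\begin{prop}\label{ingredient}
Let $\epsilon\in\{0,1\}$, and let $\Lambda$ be a symmetric relation on a set of
\[
p^2(t-\epsilon)+ww'
\]
symbols. Suppose that, apart from at most two holes of size $p^2$, the components of $\Lambda$ have at most $4p$ symbols each and at most $p^2\log p$ symbols in total. Then $\Lambda$ is the leave of a design.
\end{prop}

\begin{proof}
It suffices to obtain a leave isomorphic to $\Lambda$. Take an HTD$(k,w^{w'})$ on a set $U^*$, and call its holes \emph{parts}. Place the small components of $\Lambda$ greedily into parts, using at most half of any part. This needs only $o(w)$ parts, which we call \emph{active}. Write $\Lambda'$ for the resulting relation on $U^*$. In each active part, apply Lemma~\ref{layers} to the graph of pairs of distinct symbols not in $\Lambda'$.

Extend the HTD by covering the cliques of prime order from these decompositions, the complete graph on each inactive part, and every pair $(x,x)\notin\Lambda'$. Call the result $D^*$. Its leave consists of $\Lambda'$ and the $t$ layers in each active part.

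Let $M$ have $p^2$ symbols. If $\epsilon=0$, take $M$ disjoint from $U^*$. If $\epsilon=1$, take $M$ inside the union of the inactive parts. In both cases put $U=U^*\setminus M$, so that $|M|t+|U|$ is the required order.

Let $r$ be least with $r(p-1)+gg'\ge w$. Then $r\sim w/p$, so $r\ge gg'$ and $(r+1)k\le(p-1)/2$. Using symbols of $U$ from inactive parts, enlarge the active parts to disjoint sets of size $r(p-1)+gg'$. There remain $(1+o(1))w^2\ge p^2$ symbols of $U$, and this number is a nonnegative integer combination of $p$ and $p-1$. So the remaining symbols split into $O(w)$ sets, each of size $r'p$ or $r'(p-1)$ for some $r'\le r$. Altogether, $U$ is partitioned into $O(w)=o(t)$ sets.

Assign to these sets distinct lines of $\F_t^2$ that miss $(0,0)$ and $(0,1)$. Take the lines to be horizontal if $\epsilon=0$, and to pass through $z^*=(1,0)$ if $\epsilon=1$. Choose $k$ other slopes $\sigma_i$, and put $M_0=M$. We apply Proposition~\ref{weight} with the following designs.
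\begin{itemize}
\item If $U_z=\emptyset$, use a design on $M$ with empty leave. However, if $\Lambda$ has one or two holes of size $p^2$, use no blocks at that many of the points $(0,0),(0,1)$.
\item If $U_z$ is one of the sets of size $r'p$ or $r'(p-1)$, use a design with leave $U_z^2$, from Proposition~\ref{affine} or from Proposition~\ref{linear} with $e=0$.
\item If $U_z$ is an enlarged active part, use Proposition~\ref{linear} to cover one of its layers, with a different layer at each such $z$.
\end{itemize}
When $\epsilon=0$, each active part has $t$ points of the last kind, so all its layers are covered. Adding the blocks of $D^*$ completes the design.

When $\epsilon=1$, we have $M\sqcup U_{z^*}=U^*$, and we take $D_{z^*}=D^*$. Now each active part has only $t-1$ points of the last kind. In this case we therefore build $D^*$ from decompositions with $t-1$ layers instead of $t$. Lemma~\ref{layers} allows this, since its proof uses only the size of $t$ and not its primality. Again the leave consists of $\Lambda'$ and the prescribed holes of size $p^2$.
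\end{proof}

\section{Lower bounds}\label{sec:bounds}

\subsection{Preliminary estimates}

We must now find orders to which Proposition~\ref{ingredient} applies. The standard analytic estimates quoted below can be found in \cite[Chapters 5, 6, 8, 9 and 13]{IK}.

\begin{lemma}\label{maynard}
There are a constant $A$ and a finite list of pairs $2\le g<g'$ with $\gcd(g-1,g'-1)=1$ such that the following holds for all large $X$. For some pair in the list, there are $\gg X/(\log X)^A$ primes $p\in[X,2X]$ with $p\equiv1\pmod{210}$ for which $p+g$ and $p+g'$ are prime.
\end{lemma}

\begin{proof}
By a theorem of Maynard \cite[Theorem 3.4]{Maynard}, there is an integer $A$ with this property: given $A$ fixed distinct linear forms with positive integer coefficients whose product has no fixed prime divisor, at least three of them are prime at $\gg y/(\log y)^A$ integers of $[y,3y/2]$. Apply this with $y=X/210$ to the forms $210(x+iA!)+1$, $1\le i\le A$. The hypothesis holds, since primes dividing $210A!$ are avoided at $x=0$, and every other prime exceeds $A$.

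By the pigeonhole principle, we may fix the indices $i_1<i_2<i_3$ of three prime values. Put $g=210A!(i_2-i_1)$ and $g'=210A!(i_3-i_1)$. Every prime dividing $g'-g$ divides $g$, so $\gcd(g-1,g'-1)=1$.
\end{proof}

Let $v$ be a large integer, and set
\[
B=2A+22,\qquad L=\log v,\qquad X=v^{1/4}L^{-B/2},\qquad Y=XL^B,
\]
so that $v=X^2Y^2$. Take $g,g'$ from Lemma~\ref{maynard}, and define $\alpha$ as before. For some $P\in[X,2X]$, the set $\cP$ of primes from that lemma lying in $[P,P(1+L^{-2})]$ has size $\gg XL^{-A-2}$. Let $\cT$ be the set of primes in $[Y,Y(1+L^{-2})]$, so that $|\cT|\gg YL^{-3}$. Finally, put
\[
W=\sqrt{\alpha PY},\qquad J=\bigl(W^2,\,W^2(1+L^{-1})\bigr],\qquad H=|J|/X^2\asymp L^{B-1}.
\]

\begin{lemma}\label{triples}
There are $\gg HXYL^{-A-6}$ triples $(p,t,T)$, with $p\in\cP$, $t\in\cT$ and $T$ a prime in $[Y/5,2Y]$, such that $v/T-p^2t$ lies in the middle half of $J$.
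\end{lemma}

\begin{proof}
Let $u_*$ be the midpoint of $J$, and put
\[
T_0=\frac{v}{P^2Y}\in[Y/4,Y],\qquad v'=v-T_0u_*,\qquad \eta=\frac{T_0|J|}{10v}\asymp\frac HY.
\]
Suppose that $|\log(v'/(p^2tT))|\le\eta$. Then $T=T_0(1+O(L^{-2}))$ and $|v'-p^2tT|\le T_0|J|/5$. Hence
\[
|v/T-p^2t-u_*|\le|J|/5+O(W^2L^{-2})\le|J|/4.
\]
Fix a smooth $\psi\ge0$ supported on $[-1,1]$ with integral $1$. It suffices to show that
\[
S:=\sum_{p,t,T}(\log T)\,\psi\Bigl(\eta^{-1}\log\frac{v'}{p^2tT}\Bigr)\gg HXYL^{-A-5}.
\]
With $\Psi(\xi)=\int\psi(x)e^{-ix\xi}\,dx$, Fourier inversion gives
\[
S=\frac{\eta}{2\pi}\int_{\mathbb R}\Psi(\eta\tau)\,(v')^{i\tau}F_1(\tau)F_2(\tau)F_3(\tau)\,d\tau,
\]
where $F_1=\sum_p p^{-2i\tau}$, $F_2=\sum_t t^{-i\tau}$ and $F_3=\sum_T(\log T)T^{-i\tau}$.

The Vinogradov--Korobov zero-free region and Perron's formula give, for any fixed $D$,
\[
F_3(\tau)=\int_{Y/5}^{2Y}y^{-i\tau}\,dy+O(YL^{-D})\qquad(|\tau|\le Y^2).
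\]
By the mean value theorem for Dirichlet polynomials, $|F_1|^2$ and $|F_2|^2$ have integral $O(Y^2)$ over any interval of length $Y$. Since $\eta\ge1/Y$ and $\Psi$ decays rapidly, we have $\int|\Psi(\eta\tau)F_1F_2|\,d\tau\ll Y^2$, and the range $|\tau|>Y^2$ is negligible. Replacing $F_3$ by the integral and inverting again, we obtain
\[
S=\sum_{p,t}\int_{Y/5}^{2Y}\psi\Bigl(\eta^{-1}\log\frac{v'}{p^2ty}\Bigr)dy+O(\eta Y^3L^{-D}).
\]
The main term is $\asymp\eta Y|\cP||\cT|\gg HXYL^{-A-5}$. It dominates the error when $D=A+B+6$.
\end{proof}

Next we compare products of two primes with integers having no small prime factor, a familiar model for the primes. Let $w$ run over the primes in $(W,W(1+L^{-1})]$ and $w'$ over all primes. Put $\rho=\sum_w(\log w)/w\sim1/L$. Let $\Pi$ be the product of the primes up to a parameter $Q$. For integers $u\in J$, define
\[
\beta(u)=\sum_{ww'=u}\log w\log w',\qquad \nu(u)=\rho\,\frac{\Pi}{\varphi(\Pi)}\,1_{\gcd(u,\Pi)=1},
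\]
and let both functions vanish outside $J$. Write $f=\beta-\nu$ and $\hat f(\theta)=\sum_uf(u)e^{2\pi iu\theta}$.

\begin{lemma}\label{uniform}
For every fixed $D$ there is a fixed $D'$ such that, with $Q=L^{D'}$, we have $\sup_\theta|\hat f(\theta)|\ll X^2L^{-D}$.
\end{lemma}

\begin{proof}
Since $W^2\asymp X^2L^B$, it is enough to save an arbitrary power of $L$ over $W^2$. By Dirichlet's approximation theorem, there is a reduced fraction $a/q$ with $q\le W^2/Q$ and $|\theta-a/q|\le Q/(qW^2)$.

Suppose first that $q>Q$. The standard estimate for bilinear exponential sums gives
\[
\hat\beta(\theta)\ll W^2\bigl(q^{-1}+W^{-1}+qW^{-2}\bigr)^{1/2}L^{O(1)}\ll W^2Q^{-1/2}L^{O(1)},
\]
with an absolute exponent $O(1)$. By the fundamental lemma of the sieve, there are weights $|\lambda_d|\le1$, supported on $d\le W$, such that $\sum_{d\mid u}\lambda_d$ differs from $1_{\gcd(u,\Pi)=1}$ by $O(W^2e^{-\sqrt L})$ in $\ell^1(J)$. The exponential sum of this approximant over $J$ is
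\[
\ll\sum_{d\le W}\min\bigl(W^2/d,\ \|d\theta\|^{-1}\bigr)\ll(W^2/q+W+q)L\ll W^2L/Q.
\]
As $\rho\,\Pi/\varphi(\Pi)\ll1$, both $\hat\beta(\theta)$ and $\hat\nu(\theta)$ are small enough once $D'$ is large.

Now suppose that $q\le Q$. For any interval $J'\subseteq J$ and any class $c$ modulo $q$, the sums of $\beta$ and of $\nu$ over that class in $J'$ both equal
\[
\rho\,|J'|\,\frac{1_{\gcd(c,q)=1}}{\varphi(q)}+O(W^2L^{-D''})
\]
for every fixed $D''$. For $\beta$, apply the Siegel--Walfisz theorem to $w'$ for each $w$. For $\nu$, apply the fundamental lemma, noting that every prime factor of $q$ divides $\Pi$. Partial summation in each class now gives $\hat f(\theta)\ll QW^2L^{-D''}$, which suffices for large $D''$.
\end{proof}

\begin{prop}\label{orders}
For every sufficiently large $v$, there are $p\in\cP$, a prime $T\in[Y/5,2Y]$ and an integer $m$ such that
\begin{equation}\label{window}
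X^2/4\le v/T-m\le X^2/2
\end{equation}
and the following holds. For all $y,y'\in\{0,1,p,p^2\}$, we can write
\[
m+y+y'=p^2(t-\epsilon)+ww'
\]
with $\epsilon\in\{0,1\}$, $t\in\cT$ and primes $w,w'=(1+O(L^{-1}))W$.
\end{prop}

\begin{proof}
Fix $Q$ by Lemma~\ref{uniform} with $D=2B+8$. Given $p$, let $s$ run over the ten values of $y+y'$, and let $\epsilon_s\in\{0,1\}$ have the parity of $s$. Given also $m$ and $t$, put
\[
u_s=m+s+\epsilon_sp^2-p^2t.
\]
Let $\Omega$ be the set of pairs $(p,m)\in\cP\times\mathbb Z$ satisfying \eqref{window} for some prime $T\in[Y/5,2Y]$. Then $|\Omega|\ll X^3Y$. It suffices to find a pair in $\Omega$ such that, for each $s$, some $t\in\cT$ has $\beta(u_s)>0$. Suppose there is none. We estimate in two ways the quantity
\[
\Sigma=\sum_{X\le d\le2X}\ \sum_{x\in\mathbb Z}\Phi_d(x)^2,\qquad\text{where }\ \Phi_d(x)=\sum_{t\in\cT}f(x-d^2t).
\]

For the lower bound, let $\kappa(p,m)$ count the $t\in\cT$ for which all ten $u_s$ lie in $J$ and are coprime to $\Pi$. Fix a triple from Lemma~\ref{triples}, and let $m$ range over \eqref{window}. All the $u_s$ lie in $J$, because $X^2=o(|J|)$. Since $p\equiv1\pmod{210}$, each $s+\epsilon_sp^2$ is congruent to $0$ or $2$ modulo $210$. So coprimality excludes one class of $m$ modulo $2$, two classes modulo each of $3,5,7$, and at most ten classes modulo each larger prime up to $Q$. By the fundamental lemma, $\gg X^2(\log Q)^{-10}\gg X^2/L$ values of $m$ survive.

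A given $m$ satisfies \eqref{window} for only $O(1)$ values of $T$, as the numbers $v/T$ are spaced $\gg X^2$ apart. Therefore
\[
\sum_\Omega\kappa\gg HX^3YL^{-A-7},\qquad\text{and so}\qquad\sum_\Omega\kappa^2\gg H^2X^3YL^{-2A-14}
\]
by the Cauchy--Schwarz inequality. By our supposition, each $(p,m)\in\Omega$ has an $s$ with $\beta(u_s)=0$ for all $t\in\cT$. For that $s$, we have $\Phi_p(m+s+\epsilon_sp^2)\le-\rho\,\kappa(p,m)$. Each term of $\Sigma$ arises from at most ten pairs in this way, so
\begin{equation}\label{lower}
\Sigma\gg H^2X^3YL^{-2A-16}.
\end{equation}

For the upper bound, expand the square:
\[
\Sigma=\sum_{t,t'\in\cT}\ \sum_{X\le d\le2X}\ \sum_uf(u)f\bigl(u+d^2(t-t')\bigr).
\]
Since $|f|\ll L^2$, we have $\|f\|_2^2\ll HX^2L^4$. So the terms with $t=t'$ contribute $O(HX^3YL^4)$. Any other nonzero term has $0<|t-t'|\le H$, and there are $O(HY)$ such pairs $t,t'$.

Put $G(\theta)=\sum_{X\le d\le2X}e^{2\pi id^2\theta}$. The classical count of solutions to $d_1^2+d_2^2=d_3^2+d_4^2$ gives $\int_0^1|G|^4\ll X^2L$. By H\"older's inequality, Parseval's identity and Lemma~\ref{uniform}, each pair $t\ne t'$ contributes at most
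\[
\int_0^1|\hat f(\theta)|^2\,\bigl|G((t-t')\theta)\bigr|\,d\theta
\le\|G\|_4\,\|\hat f\|_\infty^{1/2}\,\|f\|_2^{3/2}
\ll X^3H^{3/4}L^{4-D/2}\ll X^3.
\]
Hence $\Sigma\ll HX^3YL^4$. With \eqref{lower}, this gives $H\ll L^{2A+20}$, contradicting $H\asymp L^{2A+21}$.
\end{proof}

\subsection{Proof of the main result}

\begin{proof}[Proof of Theorem~\ref{main}]
Take $C=2B$ and $k=\lfloor XL^{-B}\rfloor$. For large $v=hn$, we have $h\le v^{1/4}L^{-C}\le k-2$, so it suffices to construct an HTD$(k,h^n)$. Let $p,T,m$ be as in Proposition~\ref{orders}. Then $h,k=o(p)$ and $p=o(T)$. Each of the ten representations in that proposition satisfies \eqref{regime}, since $W\asymp XL^{B/2}$. Thus Proposition~\ref{ingredient} is available at every order $m+y+y'$. We apply Proposition~\ref{weight} over $\F_T$.

\smallskip
\emph{The symbols.} By \eqref{window}, we have $TX^2/4\le v-mT\le Tp^2/2$. So we can write
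\[
v-mT=c_0+c_1p+c_2p^2
\]
with integers $0\le c_0<p$, $T/10\le c_1<T/10+p$ and $0\le c_2\le T/2$. Then $c=c_0+c_1+c_2\le2T/3$. Let $U$ be the disjoint union of the following \emph{cells}.
\begin{itemize}
\item There are cells $A_1,\dots,A_c$, of which $c_i$ have size $p^i$ for $i=0,1,2$. The symbols of $A_s$ are assigned the line $\{(a,b):b=sa+s^2\}$.
\item For each $b\in\F_T$ there is a cell $R_b$ of size $p$. Its symbols are assigned the horizontal line at height $b$.
\end{itemize}
Call a cell \emph{large} if it has size $p^2$, and \emph{small} otherwise. Take $\sigma_i=c+i$ for $1\le i\le k$, and let $|M|=m-p$. Then $V=(M\times\F_T)\sqcup U$ has $v$ symbols. Each $U_z$ consists of one cell $R_b$ and at most two cells $A_s$, so $|M\sqcup U_z|$ is one of the orders $m+y+y'$.

Partition $M$ so that $|M_0|<h$ and the other $|M_a|$ are multiples of $h$, as nearly equal as possible. Since $m/T\le v/T^2=O(p^2)$, every $V_z$ has $O(p^2)$ symbols.

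\smallskip
\emph{The holes.} We partition $V$ into holes of size $h$ in four steps.
\begin{enumerate}
\item Partition each $M_a\times\{b\}$ with $a\ne0$.
\item Partition each large cell $A_s$, completing its last hole if necessary with symbols from $R_s$.
\item For each $b$, form one hole from $M_0\times\{b\}$ and unused symbols of $R_b$. Partition the rest of $R_b$, completing its last hole if necessary with unused symbols from the small cells $A_s$. There are enough of these, since $c_1p\ge Th$.
\item The remaining symbols lie in small cells $A_s$, and their number is a multiple of $h$. Partition them arbitrarily.
\end{enumerate}
Let $\cH\subseteq V^2$ be the relation of lying in the same hole. No hole meets two of the cells $R_b$, and each hole not contained in $U$ is contained in some $V_z$.

\smallskip
\emph{The designs $D_z$.} Give each cell a \emph{home}, which is a point on its line. The home of a large cell $A_s$ is the point where its line meets that of $R_s$. The other homes are arbitrary. Define
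\[
\Lambda_z=(\cH\cap V_z^2)\ \cup\ \bigcup\bigl\{E^2: E\subseteq U_z\text{ is a cell whose home is not }z\bigr\}.
\]
If $A_s\subseteq U_z$ is large and its home is not $z$, then $R_s$ is disjoint from $V_z$, so $A_s$ is a hole of $\Lambda_z$. There are at most two such cells.

We claim that every other component of $\Lambda_z$ has at most $4p$ symbols. The union $K$ of the small cells in $U_z$ has at most $3p$ symbols. At most three holes of $\cH$ meet both $K$ and $V_z\setminus K$, namely one from step (3) and two from step (2). So a component meeting $K$ has at most $3p+3h\le4p$ symbols. Any remaining component lies in a single hole of $\cH$. This proves the claim, and Proposition~\ref{ingredient} supplies a design $D_z$ on $M\sqcup U_z$ with leave $\Lambda_z$.

\smallskip
\emph{Verification.} A pair within one cell can be covered only at the home of that cell. A pair from two cells with non-parallel lines can be covered only at the intersection of those lines. In both cases it is covered exactly when it is not in $\cH$. The only other pairs in $U^2$ are those from distinct cells $R_b,R_{b'}$, and no $D_z$ covers them. So Proposition~\ref{weight} applies. A pair outside $U^2$ lies in some $\Lambda_z$ exactly when it lies in $\cH$.

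The resulting design therefore leaves uncovered just $\cH$ and the pairs from distinct cells $R_b,R_{b'}$. These two sets of pairs are disjoint. Adding an HTD$(k,p^T)$ with holes $R_b$ gives a design with leave $\cH$, which is the required HTD$(k,h^n)$.
\end{proof}

\subsection{Consequences}

\begin{proof}[Proof of Corollary~\ref{consequences}]
(a) The bounds on $N(h^n)$ and on $N(n)\ge N(1^n)$ follow from Theorem~\ref{main}, because $x^{1/4}/(\log x)^C$ is eventually increasing. For $N(n;h)$, carry out the proof above with $v=n$ and holes of size one, but merge $h$ symbols of $R_0$ into a single hole of $\cH$. The bound on the components of $\Lambda_z$ and the verification are unaffected. Then fill the other holes with constant blocks.

(b) We may assume that $\delta<1/12$. If $h\le n^{1/3-\delta}$, then $h\le(hn)^{1/4}n^{-3\delta/4}$, so Theorem~\ref{main} applies for large $n$ and gives more than is claimed. Otherwise, the direct product and part (a) give
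\[
N(h^n)\ge\min\{N(h),N(1^n)\}\ge n^{1/12-\delta}.\qedhere
\]
\end{proof}

\section{Future directions}\label{sec:future}

Theorem~\ref{main} is still far from the upper bound $N(h^n)\le n-2$ noted in \cite{BDD}. It also does not answer the question of Erd\H{o}s whether $N(n)\gg n^{1/2}$; see \cite[Problem 724]{Bloom}. Example~\ref{pp1} attains that rate at the orders $p(p+1)$, and Proposition~\ref{ingredient} attains the exponent $1/3$ at the orders used in our proof. The last factor of $k$ is spent on reaching every order and on placing every symbol in a hole. A version of Propositions~\ref{affine} and~\ref{linear} with two disjoint holes of independently chosen sizes would be a natural step towards saving it.

The constant $v_0$ is ineffective as the proof stands, because of the Siegel--Walfisz theorem. The constructions of Section~\ref{sec:direct} are explicit, however, and may be useful as ingredients for tables of small orders. Finally, it would be interesting to raise the exponent $1/12$ in Corollary~\ref{consequences}(b) to $1/4$.

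\end{document}
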